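\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\NS}{\operatorname{NS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Oka property \\ of compact hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

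\begin{abstract}
We prove that every compact hyperk\"ahler manifold that is deformation equivalent to a Hilbert scheme of points on a K3 surface or to a generalised Kummer variety is an Oka manifold, with the possible exception of the countably many of maximal Picard number. For fourfolds of $\mathrm{K3}^{[2]}$ type there are no exceptions. In particular, the variety of lines on every smooth cubic fourfold is Oka. In an arbitrary deformation class with $b_2\geq 8$, we prove the Oka property for all manifolds whose period plane contains exactly one rational line. The main tool is a persistence theorem for holomorphic Lagrangian foliations with complete leaves, which requires no Diophantine condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A complex manifold $Y$ is an \textit{Oka manifold} if holomorphic maps to $Y$ from neighbourhoods of convex compact sets $K\subset\C^m$, $m\geq 1$, are uniform limits on $K$ of entire maps $\C^m\to Y$. This is equivalent to the Oka principle, with approximation and interpolation, for maps from Stein manifolds to $Y$ (see \cite{Forstneric}). Forstneri\v c and L\'arusson \cite{FL} took up the problem of locating the Oka manifolds in the classification of compact complex manifolds. They proved that Kummer surfaces are strongly dominable, and left open whether any K3 surface is Oka.

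There has been much progress in the past year. Xie and Zhao showed that the periods of Oka K3 surfaces are dense \cite{XZ}, and a preprint of OpenAI shows that all K3 surfaces are Oka \cite{OAI}. An, Du, Guo, Wang, and Xie found a local characterisation of Oka manifolds and deduced that rationally connected projective manifolds are Oka \cite{ADGWX}. The next class to understand is that of compact K\"ahler manifolds of higher dimension with vanishing first Chern class. Up to finite coverings, they are products of tori, Calabi--Yau manifolds, and hyperk\"ahler manifolds. This paper is about the last of these.

\begin{definition}
(a) A \textit{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2)$ is spanned by a symplectic form $\sigma$. We write $\dim X=2n$ and assume throughout that $n\geq 2$. The Beauville--Bogomolov form $q$ on $H^2(X,\Z)$ has signature $(3,b_2-3)$.

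(b) $X$ is of \textit{$\mathrm{K3}^{[n]}$ type}, or of \textit{Kummer type}, if it is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface, or to a generalised Kummer variety, respectively \cite{Beauville}.

(c) The \textit{period plane} $P_X\subset H^2(X,\R)$ is spanned by the classes of $\Re\sigma$ and $\Im\sigma$. The \textit{rational rank} of $X$ is the dimension of $P_X\cap H^2(X,\Q)$ over $\Q$.
\end{definition}

Apart from O'Grady's two deformation classes in dimensions 6 and 10, the two series in (b) comprise all known hyperk\"ahler manifolds. The rational rank is $2$ exactly when the Picard number takes its maximal value $b_2-2$. Each deformation class contains only countably many such manifolds.

Examples of Oka hyperk\"ahler fourfolds are given in \cite{XZ}, and a criterion for a Hilbert scheme to be Oka in \cite{ADGWX2}. The very general member of a deformation class, or of a locally complete projective family, is not a Hilbert scheme and has no fibration. For the known types, its Kobayashi pseudodistance vanishes by the work of Kamenova, Lu, and Verbitsky \cite{KLV} (see also \cite{Verbitsky2} and \cite{KL}). To our knowledge it was not known to be dominable by $\C^{2n}$. Our main result is the following.

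\begin{theorem} \label{t:main}
A hyperk\"ahler manifold of $\mathrm{K3}^{[n]}$ type or of Kummer type is Oka if its Picard number is not maximal.
\end{theorem}

In the most studied case we can remove the restriction.

\begin{theorem} \label{t:fourfolds}
Every hyperk\"ahler manifold of $\mathrm{K3}^{[2]}$ type is Oka. In particular, the variety of lines on every smooth cubic fourfold is Oka, and so is every smooth double EPW sextic.
\end{theorem}

The standard properties of Oka manifolds \cite{Forstneric}, and the main result of \cite{FL2}, now give the following.

\begin{corollary}
Let $X$ be as in Theorem \ref{t:main} or Theorem \ref{t:fourfolds}. For every $x\in X$, there is a holomorphic map $\C^{2n}\to X$ that takes $0$ to $x$ and is a local biholomorphism at $0$. The Kobayashi--Royden pseudometric and the Kobayashi--Eisenman volume form of $X$ vanish identically, and $X$ contains a dense entire curve. If $X$ is projective, then it is elliptic in the sense of Gromov.
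\end{corollary}

Part of our argument does not depend on the deformation type. For unknown types it uses the SYZ conjecture, recently proved by Engel and Mauri \cite{EM} and by OpenAI \cite{OAI2}.

\begin{theorem} \label{t:rank-one}
A hyperk\"ahler manifold with $b_2\geq 8$ and rational rank $1$ is Oka.
\end{theorem}

The plan of the proof is to find a manifold $X_0$ all of whose small deformations are Oka, and to transport this information by the monodromy group. In rational rank $1$, only those deformations are considered whose period planes contain a given rational vector. This is also the plan of \cite{OAI}. It rests on Verbitsky's description of orbit closures \cite{Verbitsky2}, and the use of a manifold $X_0$ with two Lagrangian fibrations goes back to \cite{KLV}.

The difficulty is that a general deformation destroys the fibrations. We show that on suitable open sets they survive as holomorphic foliations whose leaves are quotients of $\C^n$ (Theorem \ref{t:persistence}). This is an analogue for noncompact leaves of Voisin's theorem on the stability of compact Lagrangian submanifolds \cite{Voisin}. Since we need all nearby periods, we cannot impose a Diophantine condition, as in the construction of Levi-flat tori in K3 surfaces by Koike and Uehara \cite{KU}. In \cite{OAI} this problem is solved for surfaces by sewing chains of annuli. For $n\geq 2$ the equations for the leaves are overdetermined, and we proceed differently. We solve a determined part of the system, in which no small divisors occur, and show that the remaining equations follow from the Hodge--Riemann relations along the leaves.

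For hyperk\"ahler manifolds of the known types, the outcome is as follows.
\begin{itemize}
\item Rational rank $0$: those of $\mathrm{K3}^{[n]}$ and Kummer type are Oka. We do not settle O'Grady's two types.
\item Rational rank $1$: all are Oka.
\item Rational rank $2$: those of $\mathrm{K3}^{[2]}$ type are Oka. We do not settle the other types.
\end{itemize}

In Section \ref{s:blow-up}, we show that the manifolds in Theorems \ref{t:main} and \ref{t:rank-one} remain Oka when finitely many points are removed or blown up.

\section{Unobstructed tubes persist} \label{s:persistence}

\noindent
Let $X_0$ be a hyperk\"ahler manifold of dimension $2n$. We let $t$ run through a sequence tending to $0$ in its Kuranishi space. The fibres $X_t$ are identified with $X_0$ as smooth manifolds, and their symplectic forms are normalised so that $\sigma_t\to\sigma_0$. Unless otherwise stated, convergence means $C^\infty$ convergence on compact sets.

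\begin{definition}
A \textit{tube} in $X_0$ consists of a compact connected manifold $M$ of real dimension $3n$, pointwise independent closed real 1-forms $\rho_1,\ldots,\rho_n$ on $M$, an open ball $\B\subset\R^n$ about $0$ with coordinates $h_1,\ldots,h_n$, and a local diffeomorphism $\iota:M\times\B\to X_0$. We require that, in the structure induced by $\iota$, the forms $\rho_j+i\,dh_j$ are holomorphic and their common kernel $F$ is Lagrangian. If $\iota$ maps each leaf of $F$ onto a smooth fibre of a Lagrangian fibration $\pi$, we speak of a \textit{tube for} $\pi$.
\end{definition}

We view $F$ both as a foliation of $M$ and as a foliation of $M\times\B$ tangent to the slices $M\times\{h\}$. When a torus acts along the leaves, a leafwise form is called \textit{basic} if it is invariant and its contractions with the generators of the action vanish.

\begin{definition} \label{d:unobstructed}
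A tube is \textit{unobstructed} along the sequence $(X_t)$ if, after shrinking $\B$, there are maps $\iota_t\to\iota$, closed real 1-forms $\rho_j^t\to\rho_j$ on $M$ with common kernel $F_t$, and complex 1-forms $\alpha_t\to 0$ on $M\times\B$, such that
\[ \iota_t^*\sigma_t=d\alpha_t+\kappa_t \quad\textrm{on } F_t, \]
and one of the following holds.

(a) $\kappa_t=0$.

(b) A real $n$-torus $\T$ acts freely on $M$, with orbits tangent to $F$ and to every $F_t$. It preserves the complex structure induced by $\iota$ on $M\times\B$, a K\"ahler class of $X_0$ vanishes on its orbits, and $\kappa_t$ is basic.
\end{definition}

\begin{theorem} \label{t:persistence}
Suppose that a tube is unobstructed along $(X_t)$. After shrinking $\B$, for small $t$ there are local diffeomorphisms $g_t:M\times\B\to X_t$, converging to $\iota$ in $C^1$, with the following property. Give the universal covering space of $M\times\B$ the complex structure induced by $g_t$. Then each leaf of the lift of $F_t$ has an open neighbourhood with a holomorphic $\C^n$-action whose orbits are leaves.
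\end{theorem}

We begin by setting up some leafwise Hodge theory. In case (b), let $\Av$ denote averaging over $\T$. In case (a), put $\Av=0$ and let \textit{basic} mean zero. Let $\omega$ be the pullback to $M=M\times\{0\}$ of a K\"ahler form on $X_0$. In case (b) we take it in the given class and average it, so that it is invariant and vanishes on the orbits. Extend the resulting K\"ahler metric on $F$ to a Riemannian metric on $M$, invariant in case (b). Polar decomposition gives $\omega$-compatible complex structures $I_t$ on the bundles $F_t$. They converge to the complex structure of $F$ at $h=0$, and they are $\T$-invariant in case (b). They need not be integrable.

Types and norms of leafwise forms will refer to $I_t$ and $\omega$, and $L^2$ norms to the volume form $\omega^n\wedge\rho^t$, where $\rho^t=\rho_1^t\wedge\cdots\wedge\rho_n^t$. Write $d_F$ for the exterior derivative along $F_t$. Since $\omega$ and $\rho^t$ are closed, we can integrate by parts along the leaves. Let $\E_t\subset L^2(M,F_t^*)$ be the closed real subspace spanned by the smooth basic 1-forms and the forms $d_F\varphi$, $\varphi\in C^\infty(M,\R)$. Let $\Pi_t$ be the orthogonal projection onto $\E_t$. The next lemma is in the spirit of the leafwise Hodge decomposition of \'Alvarez L\'opez and Kordyukov \cite{AK}.

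\begin{lemma} \label{l:projection}
For every $k\geq0$, the operator $\Pi_t$ is bounded on the Sobolev space $H^k(M,F_t^*)$, uniformly for small $t$.
\end{lemma}

\begin{proof}
The tangent bundle of $M$ is spanned by finitely many vector fields $Z$ such that the functions $\rho_j^t(Z)$ are constant. We choose them to converge as $t\to0$ and to be $\T$-invariant in case (b). Their flows preserve $F_t$, so the pullback $U_s$ by the time-$s$ map of $Z$ acts on $L^2(M,F_t^*)$ and preserves $\E_t$.

Drop the index $t$. We have $\langle U_s\xi,U_s\xi'\rangle=\langle C_s\xi,\xi'\rangle$ for a smooth family of bundle endomorphisms $C_s$ with $C_0=1$. The operator $U_{-s}\Pi U_s$ is the projection onto $\E$ that is orthogonal for this new inner product. Hence
\[ U_{-s}\Pi U_s=(\Pi C_s\vert_\E)^{-1}\,\Pi C_s. \]
The right-hand side is differentiable in the operator norm, and its derivative at $s=0$ is $\Pi\dot C_0(1-\Pi)$. It follows that for $\xi\in H^1$,
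\[ \mathcal L_Z\Pi\xi=\Pi\mathcal L_Z\xi-\Pi\dot C_0(1-\Pi)\xi. \]
The Lie derivatives $\mathcal L_Z$ control all first derivatives, and $\dot C_0$ is bounded in $C^\infty$ uniformly in $t$. The lemma follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:persistence}]
\textit{Step 1: Graphs over the tube.} After shrinking $\B$, there are smooth maps $\Psi_t(m,h,w)$ into $X_t$, defined for $w$ in a fixed ball about $0$ in $\C^n$ and converging as $t\to0$, such that $\Psi_t(m,h,0)=\iota_t(m,h)$ and $\Psi_t(m,h,\cdot)$ is a holomorphic Lagrangian embedding transverse to $d\iota_t(F_t)$. Indeed, a partition of unity gives a smooth family of holomorphic charts $(T_xX_t,0)\to(X_t,x)$ tangent to the identity, and Moser's argument turns them into Darboux charts. We restrict these to a smooth family of complex Lagrangian subspaces transverse to $d\iota_t(F_t)$. This family is a trivial bundle, because the forms $\rho_j+i\,dh_j$ trivialise the normal bundle of $F$.

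The radial homotopy formula in $w$ gives $\Psi_t^*\sigma_t=\iota_t^*\sigma_t+d\lambda_t$. Since $\Psi_t^*\sigma_t$ vanishes on the $w$-balls, $\lambda_t$ has no $dw$ or $d\bar w$ components. Therefore, if $g(m)=\Psi_t(m,h,u(m))$ for a fixed $h$ and a small map $u:M\to\C^n$, then
\begin{equation} \label{e:tau}
\tau:=g^*\sigma_t\vert_{F_t}=d_F\beta+\kappa_t, \qquad \beta=\alpha_t+\lambda_t(m,h,u(m)).
\end{equation}
Here and below, forms are restricted to $F_t$. The essential point is that $\beta$ contains no derivatives of $u$.

The part of $\lambda_t$ linear in $w$ is $\sigma_t(\partial_w\Psi_t\cdot w,\,d\iota_t(\cdot))$. For $t=0$ it maps $\C^n$ isomorphically onto the complex linear forms on $F$. We may thus use $\xi=\Re\lambda_t\in F_t^*$ as a fibre coordinate in place of $w$. Write
\[ (\Im\lambda_t)\circ I_t=\xi+R_t(m,h,\xi). \]
The maps $R_t$ are smooth, converge as $t\to 0$, and vanish at $\xi=0$. Also, $\partial_\xi R_0(m,0,0)=0$, because a complex linear form $\lambda$ satisfies $(\Im\lambda)\circ I=\Re\lambda$.

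\smallskip\noindent
\textit{Step 2: A determined system.} Fix an integer $k>3n/2+3$ and consider the equation
\begin{equation} \label{e:fixed-point}
\xi=-(1-\Pi_t)\Re\alpha_t-\Pi_t\big((\Im\alpha_t)\circ I_t+R_t(\cdot,h,\xi)\big)
\end{equation}
in $H^k(M,F_t^*)$. If $\B$ and $t$ are small, the map $\xi\mapsto R_t(\cdot,h,\xi)$ has an arbitrarily small Lipschitz constant on a small ball in $H^k$. By Lemma \ref{l:projection}, and since $\alpha_t\to0$, the right-hand side of \eqref{e:fixed-point} is a contraction of this ball for small $t$. As $\Pi_t$ is independent of $h$, the fixed point depends smoothly on $h$. It tends to $0$ in $H^k$ as $t\to 0$, together with its first derivatives in $h$. We obtain maps $g_t:M\times\B\to X_t$ of class $C^3$ that converge to $\iota$ in $C^1$. On each slice, the form $\beta$ in \eqref{e:tau} satisfies
\begin{equation} \label{e:system}
\Re\beta\in\E_t, \qquad (\Im\beta)\circ I_t\perp\E_t.
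\end{equation}

\smallskip\noindent
\textit{Step 3: The leaves are Lagrangian.} We first show that on each slice,
\begin{equation} \label{e:half}
\lVert\tau^{0,2}\rVert_{L^2}=\tfrac12\lVert\tau\rVert_{L^2}.
\end{equation}
Since $\Av$ is an orthogonal projection that preserves types, it suffices to prove this for $(1-\Av)\tau$ and $\Av\tau$ separately.

By the first condition in \eqref{e:system}, $(1-\Av)\Re\beta$ is $d_F$-closed and $\Av\Re\beta$ is basic. By the second,
\[ \int_M d_F\varphi\wedge\Im\beta\wedge\omega^{n-1}\wedge\rho^t=0 \quad\textrm{for all }\varphi\in C^\infty(M), \]
so $d_F\Im\beta$ is primitive. Hence $(1-\Av)\tau=i\theta$, where $\theta=d_F(1-\Av)\Im\beta$ is real, primitive, and leafwise exact. Stokes' theorem and the pointwise Hodge--Riemann relations give
\[ 0=\int_M\theta\wedge\theta\wedge\omega^{n-2}\wedge\rho^t=c\,\big(2\lVert\theta^{0,2}\rVert^2-\lVert\theta^{1,1}\rVert^2\big) \]
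with $c\neq0$. Thus $\lVert\theta\rVert^2=4\lVert\theta^{0,2}\rVert^2$, as required.

In case (b), the tangent space $V$ to an orbit is Lagrangian for $\omega$, so $F_t$ is the orthogonal sum $V\oplus I_tV$. The invariant form $(\Av\Im\beta)\circ I_t$ is orthogonal to all basic forms, so it vanishes on $I_tV$. This says that $\Av\Im\beta$ is basic. Therefore $\Av\tau=d_F\Av\beta+\kappa_t$ is basic. In unitary coordinates $x+iy$ on a fibre of $F_t$ with $V=\{y=0\}$, it has the form $\sum a_{jl}\,dy_j\wedge dy_l$. The $(0,2)$-part of such a form has half its norm. This proves \eqref{e:half}.

On the other hand, write $dg_t\vert_{F_t}=g'+g''$, with $g'$ complex linear and $g''$ antilinear. Given $\epsilon>0$, for small $\B$ and $t$ we have $\lvert g''\rvert\leq\epsilon$, while $g'$ is uniformly injective and its image $L$ is close to a complex Lagrangian subspace. In particular, $\sigma_t$ pairs $L$ with its Hermitian orthogonal complement in a uniformly nondegenerate way. We have $\tau^{2,0}=g'^*\sigma_t$ and $\tau^{0,2}=g''^*\sigma_t$, and the sesquilinear form $\sigma_t(g'\cdot,g''\cdot)$ is bounded by a constant times $\lvert\tau^{1,1}\rvert$. For a unit vector $y$, write $g''y=g'y_1+y_2$ with $y_2\perp L$. Then $y_1$ and $y_2$ are $O(\epsilon)$. Moreover,
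\[ \sigma_t(g'\cdot,y_2)=\sigma_t(g'\cdot,g''y)-\tau^{2,0}(\cdot,y_1), \]
so $y_2=O(\lvert\tau\rvert)$. Expanding $\sigma_t(g''x,g''y)$ now gives the pointwise bound $\lvert\tau^{0,2}\rvert\leq C\epsilon\lvert\tau\rvert$, with $C$ independent of $t$ and $h$. If $C\epsilon<\frac12$, then \eqref{e:half} forces $\tau=0$.

A real $2n$-plane on which $\sigma_t$ vanishes is complex, since its complex span is isotropic. Thus $g_t$ maps the leaves of $F_t$ to immersed complex Lagrangian submanifolds.

\smallskip\noindent
\textit{Step 4: The action.} Pull back the complex structure and the symplectic form $\sigma$ of $X_t$ by $g_t$. On the universal covering space, primitives of the forms $\rho_j^t$ and the functions $h_j$ define a submersion $p:\widetilde M\times\B\to\R^n\times\B$. Since $M$ is compact, $p$ is a fibre bundle. Its base is simply connected, so its fibres are connected. They are the leaves.

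For $y\in\R^{2n}$, let $Y$ be a vector field on $M\times\B$ with $dp(Y)=y$, and set $\eta_y=\sigma(Y,\cdot)\vert_{F_t}$. This leafwise $(1,0)$-form depends only on $y$. The flow of $Y$ preserves $F_t$, so $d_F\eta_y=\mathcal L_Y\sigma\vert_{F_t}=0$. Hence $\eta_y$ is closed and holomorphic on each leaf. The $n$ forms $\eta_y$ with $y=\partial/\partial h_j$ are a complex coframe of the leaves for $t=0$, and so also for small $t$ after shrinking $\B$. The dual holomorphic vector fields on a leaf commute, and they are complete because $M$ is compact. Every leaf is therefore covered by $\C^n$.

For arbitrary $y$, the coefficients of $\eta_y$ in this coframe are bounded and holomorphic on each leaf, so they are constant on it. Since $\sigma$ identifies the normal bundle of a leaf with its holomorphic cotangent bundle, the complex structure that $dp$ induces on $\R^{2n}$ is constant along each fibre of $p$. We get an almost complex structure on $\R^n\times\B$ for which $p$ is holomorphic. It is integrable, because $p$ maps small complex transversals diffeomorphically onto open sets.

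Finally, take holomorphic coordinates $a_1,\ldots,a_n$ on a small open set $O\subset\R^n\times\B$. The Hamiltonian vector fields of the functions $a_j\circ p$ are holomorphic on $p^{-1}(O)$, commute, and span the tangent spaces of the leaves. Their pairings with the forms $\eta_y$ are constant on each leaf, so they are complete. They generate the required action.
\end{proof}

\section{Two unobstructed tubes imply the Oka property} \label{s:criterion}

\noindent
Let $\D_r\subset\C$ be the open disc of radius $r$ about $0$, and $\D=\D_1$. Following \cite{ADGWX}, Definition 1.2, a complex manifold $Y$ of dimension $d$ has the \textit{local approximation property} at $x$ if there are a neighbourhood $V$ of $x$, a number $r>0$, radii $r_\nu\to\infty$, and holomorphic maps
\[ s_{j,\nu}:V\times\D_{r_\nu}\to Y,\qquad s_{j,\nu}(y,0)=y,\qquad j=1,\ldots,d, \]
converging locally uniformly on $V\times\D_r$ to maps $s_j$ such that the derivatives of $s_1(x,\cdot),\ldots,s_d(x,\cdot)$ at $0$ form a basis of $T_xY$. Let $G(Y)$ be the open set of such points.

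\begin{theorem}[\cite{ADGWX}, Theorems 1.3 and 1.9] \label{t:LAP}
A connected complex manifold $Y$ is Oka if and only if $G(Y)=Y$. This holds if $G(Y)$ contains the complement of a proper closed subvariety.
\end{theorem}

We need two ways of enlarging $G(Y)$. They are adaptations of arguments in \cite{OAI} and \cite{ADGWX}, and are proved in the Appendix.

\begin{proposition} \label{p:propagation}
{\rm (i)} Let $e:W\to Y$ be a local biholomorphism, where $W$ has a holomorphic $\C^n$-action. Then $e^{-1}(G(Y))$ is a union of orbits.

{\rm (ii)} If $f$ is a holomorphic map from a neighbourhood of $\overline\D$ to $Y$ and $f(\partial\D)\subset G(Y)$, then $f(\D)\subset G(Y)$.
\end{proposition}

The pullback of an ample class by a Lagrangian fibration is $q$-isotropic. We call two Lagrangian fibrations \textit{independent} if these classes are not proportional.

\begin{proposition} \label{p:criterion}
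Let $X_0$ have independent Lagrangian fibrations $\pi_1$ and $\pi_2$, each with a tube that is unobstructed along $(X_t)$. Then $X_t$ is Oka for small $t$.
\end{proposition}

\begin{proof}
Let $\Omega\subset X_0$ be the open set of points having a neighbourhood that is contained in $G(X_t)$ for all small $t$. By compactness and Theorem \ref{t:LAP}, it suffices to show that $\Omega=X_0$.

First, $\Omega$ contains every holomorphic disc $f$ in $X_0$ whose boundary it contains. Indeed, the graph of $f$ has a Stein neighbourhood in the product of $\C$ with the total space of the Kuranishi family. Flowing along holomorphic vector fields there, we deform $f$ to discs in $X_t$ with any given centre near $f(0)$. Proposition \ref{p:propagation}(ii) then shows that $f(0)\in\Omega$.

Next, apply Theorem \ref{t:persistence} to both tubes, and let $A_2$ be a fibre of $\pi_2$ covered by the second shrunken tube. If $\ell_1,\ell_2$ are the two isotropic classes, then by the Fujiki relation, $\int_{A_2}\ell_1^n$ is a positive multiple of $q(\ell_1,\ell_2)^n>0$. So $\pi_1$ maps $A_2$ onto its base. The fibres of $\pi_1$ covered by the first tube form an open set, so one of them, $A_1$, meets $A_2$ transversally at a point $a$. For small $t$, through every point of a fixed neighbourhood of $a$ pass transverse leaves of the two deformed tubes. The two $\C^n$-actions show that this neighbourhood lies in $G(X_t)$. Let $x\in A_1$. Since $F_t\to F$ and $g_t\to\iota$, for small $t$ every point close to $x$ lies on a leaf of the first deformed tube that enters this neighbourhood. By Proposition \ref{p:propagation}(i), $x\in\Omega$. Thus $A_1\subset\Omega$, and likewise $A_2\subset\Omega$.

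Let $B^\circ$ be the connected Zariski-open subset of the base over which $\pi_1$ is a smooth family of tori. The set $V$ of points of $B^\circ$ whose fibres lie in $\Omega$ is open and nonempty. Let $b_0\in B^\circ$ be in its closure. Since $A_2$ meets every fibre, $\pi_1$ has a holomorphic section with values in $\Omega$ over a coordinate ball $O\subset B^\circ$ about $b_0$. Exponentiating along the fibres gives a surjective holomorphic map $O\times\C^n\to\pi_1^{-1}(O)$. The preimage $\Omega'$ of $\Omega$ contains $O\times\{0\}$. It is pseudoconvex, by the disc property of $\Omega$ and the Kontinuit\"atssatz. Hence, for each $z\in\C^n$, the function
\[ b\mapsto-\log\sup\{r:(b,\zeta z)\in\Omega'\textrm{ for all }\zeta\in\D_r\} \]
is plurisubharmonic on $O$ or identically $-\infty$. It equals $-\infty$ on the nonempty open set $V\cap O$, and so everywhere. Thus $O\subset V$, and we conclude that $V=B^\circ$.

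The complement of $\Omega$ now lies in a proper subvariety of $X_0$. Every point of $X_0$ is the centre of a small disc whose boundary avoids this subvariety, so $\Omega=X_0$.
\end{proof}

\section{Tubes in Hilbert schemes and Kummer varieties} \label{s:flat}

\begin{proposition} \label{p:flat}
For each $n\geq2$, there are a manifold $X_0$ of $\mathrm{K3}^{[n]}$ type and one of Kummer type, of dimension $2n$, with two independent Lagrangian fibrations, each having a tube that is unobstructed along every sequence of deformations.
\end{proposition}

\begin{proof}
Let $E=\C/\Z[i]$ and $A=E\times E$, with coordinates $(z,y)$. Let $X_0$ be either the Hilbert scheme of $n$ points on the Kummer surface $S$ of $A$, or the variety of subschemes of $A$ of length $n+1$ with sum zero. The two projections of $A$ induce independent Lagrangian fibrations $X_0\to\P_n$. By symmetry, it suffices to consider the one given by $y$.

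Let $T^3=E\times\R/\Z$, with coordinates $(z,\Re y)$. In the first case, put $M=(T^3)^n$ and choose distinct numbers $b_1,\ldots,b_n\in(0,\frac12)$. Note that the region $0<\Im y<\frac12$ of $A$ embeds in $S$. Let $\iota$ send $(m,h)$ to the subscheme consisting of the points
\[ (z_j,y_j)\in A,\qquad (z_j,\Re y_j)=m_j,\qquad \Im y_j=b_j+h_j. \]
In the second case, let $M\subset(T^3)^{n+1}$ be the kernel of the sum map, choose distinct $b_1,\ldots,b_{n+1}\in\R/\Z$ with sum zero, put $h_{n+1}=-h_1-\cdots-h_n$, and use the same formula. For small $\B$ the points are distinct. With $\rho_j=d\Re y_j$, $j\leq n$, we get a tube for our fibration, and we may assume that $\iota^*\sigma_0=\sum dz_j\wedge dy_j$.

By \cite{Beauville}, $H^2(X_0,\C)$ is spanned by the classes induced from $S$ or $A$ and the class of the divisor of nonreduced subschemes. The tube avoids this divisor. Hence $\iota^*\sigma_t$ is cohomologous to $\sum\mathrm{pr}_j^*c_t$, where $\mathrm{pr}_j:M\to T^3$ are the projections and $c_t$ is a constant complex 2-form on $T^3$, \textit{the same for all} $j$, with $c_t\to c_0=dz\wedge d\Re y$. Therefore
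\[ \iota^*(\sigma_t-\sigma_0)-\sum\mathrm{pr}_j^*(c_t-c_0)=d\alpha_t \]
with $\alpha_t\to0$. On each slice $M\times\{h\}$ this reads $\iota^*\sigma_t=\sum\mathrm{pr}_j^*c_t+d\alpha_t$.

The equation $c_t\wedge\nu=0$ imposes two real linear conditions on a constant real 1-form $\nu$ on $T^3$. For $t=0$ its solutions are the multiples of $d\Re y$, so it has solutions $\nu_t\to d\Re y$. Put $\rho_j^t=\mathrm{pr}_j^*\nu_t$, $j\leq n$. Every projection, including the last one in the Kummer case, maps $F_t$ into the kernel of $\nu_t$, on which $c_t$ vanishes. So condition (a) of Definition \ref{d:unobstructed} holds with $\iota_t=\iota$.
\end{proof}

\section{Tubes from maximal degenerations} \label{s:degenerations}

\noindent
Fix a connected component $\M$ of the moduli space of marked hyperk\"ahler manifolds with lattice $\Lambda$. We use the markings to identify $H^2(X,\Z)$ with $\Lambda$. The monodromy group $\Gamma$, which is the stabiliser of $\M$, has finite index in $O(\Lambda)$, and the period map is surjective on $\M$ (\cite{Huybrechts}, \cite{Verbitsky1}, \cite{Markman}). In this section we prove the following.

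\begin{proposition} \label{p:degeneration}
Suppose that $b_2\geq8$ or that $\M$ is of Kummer type, and let $v\in\Lambda$ with $q(v)>0$. Then there is $X_0\in\M$ with $v\in P_{X_0}$ and with two independent Lagrangian fibrations, each having a tube that is unobstructed along every sequence $(X_t)$ with $v\in P_{X_t}$.
\end{proposition}

Along such a sequence we normalise the symplectic forms by $[\Im\sigma_t]=v$. The next lemma uses the conservation of the imaginary parts of action integrals, as is done for elliptic K3 surfaces in \cite{OAI}.

\begin{lemma} \label{l:actions}
Let $\pi$ be a Lagrangian fibration of a projective manifold $X_0\in\M$ with $[\Im\sigma_0]=v$. Let $W\to R$ be its pullback by a local biholomorphism from a connected manifold $R$ to the set $B^\circ$ over which $\pi$ is smooth. Let $\gamma_1,\ldots,\gamma_n$ be monodromy-invariant integral homology classes of degree $1$ in the fibres of $W\to R$. Suppose that
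\begin{itemize}
\item an ample class vanishes on $\gamma_j\wedge\gamma_l$ for all $j,l$;
\item the holomorphic 1-forms $\eta_j=\int_{\gamma_j}\sigma_0$ are a coframe on $R$; and
\item $\Im\eta_j=dh_j$, where $h:R\to\B$ is a proper map onto a ball.
\end{itemize}
Then $W\to X_0$ is a tube for $\pi$, unobstructed along every sequence with $[\Im\sigma_t]=v$.
\end{lemma}

\begin{proof}
The classes $\gamma_j$ span a real $n$-torus $\T$, which acts freely and holomorphically on $W$ by translations in the fibres. The corresponding vector fields $V_j$ satisfy $\sigma_0(V_j,\cdot)=\eta_j$. These forms are closed, so $\T$ preserves $\sigma_0$. The restriction map from $H^2(X_0,\C)$ to the cohomology of a smooth fibre has rank one (\cite{Matsushita1}, Lemma 2.2). Hence all of $H^2(X_0,\C)$ vanishes on the orbits of $\T$.

On $W$ we can write $\sigma_t=\Av\sigma_t+d\alpha_t$ with $\alpha_t\to0$. The forms $\eta_j^t=(\Av\sigma_t)(V_j,\cdot)$ are closed and invariant, and they converge to $\eta_j$. They vanish on the orbits, because the restriction of $\Av\sigma_t$ to an orbit is invariant and exact. Moreover, $\Im(\Av\sigma_t-\sigma_0)=d\mu$ for an invariant form $\mu$, so $\Im(\eta_j^t-\eta_j)=-d(\mu(V_j))$. Thus $\Im\eta_j^t=dh_j^t$ with invariant functions $h_j^t\to h_j$.

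Let $M=\{h=0\}\subset W$. Near $M$, identify $\{h^t=0\}$ with $M$ by equivariant diffeomorphisms tending to the identity. Lift the coordinate vector fields of $\B$ through $h^t$ to invariant vector fields annihilated by all $\Re\eta_j^t$, converging as $t\to0$. After shrinking $\B$, radial transport gives equivariant maps $\iota_t:M\times\B\to W$, converging to the map $\iota$ defined in the same way for $t=0$. The closed form $\iota_t^*\Re\eta_j^t$ annihilates the radial vector field, so it is the pullback of a form $\rho_j^t$ on $M$. Hence $\iota_t^*\eta_j^t=\rho_j^t+i\,dh_j$. For $t=0$ we get a tube for $\pi$. The restriction $\kappa_t$ of $\iota_t^*\Av\sigma_t$ to $F_t$ is basic by the definition of $\eta_j^t$, so condition (b) of Definition \ref{d:unobstructed} holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:degeneration}]
\textit{Step 1: Two fibrations.} The space $v^\perp$ contains two mutually orthogonal rational hyperbolic planes. For $b_2\geq8$ this follows from Meyer's theorem. For Kummer type it follows from Witt's theorem, since $\Lambda$ contains three orthogonal hyperbolic planes. Take isotropic bases $w,w^*\in\Lambda_\Q$ and $e,f\in\Lambda$ of the two planes, with $q(w,w^*)=1$. The lattice $K=\Lambda\cap\langle v,w,w^*,e,f\rangle^\perp$ is negative definite of rank $b_2-5\geq2$, so it has primitive vectors $k$ with $a=-q(k)$ arbitrarily large. The lattice $\Z e+\Z(af+k)$ has bounded index in its saturation $L\subset\Lambda$, and all its squares are multiples of $a$. So the nonzero squares in $L$ can be made as large in absolute value as we please (compare \cite{KV}).

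By Amerik and Verbitsky \cite{AV}, the walls of the K\"ahler cones of the manifolds in $\M$ are orthogonal to integral $(1,1)$-classes of bounded negative square. Hence, for a suitable $L$, every $X\in\M$ with $\NS(X)=L$ is projective and its ample cone is the whole positive cone. The two boundary rays are rational and define independent Lagrangian fibrations. This is the SYZ theorem: see \cite{Matsushita2} for $\mathrm{K3}^{[n]}$ and Kummer type, and \cite{EM}, Theorem 1.2, in general.

\smallskip\noindent
\textit{Step 2: A degeneration.} For a real vector $x$ orthogonal to $v$, $w$, $w^*$, and $L$, and for $\Im\zeta>0$, put
\[ \sigma(\zeta)=w^*+\zeta v+x-\tfrac12q(\zeta v+x)\,w. \]
Then $q(\sigma(\zeta))=0$ and $q(\sigma(\zeta),\overline{\sigma(\zeta)})=2(\Im\zeta)^2q(v)$, so these points lie in a component $\mathcal D$ of the period domain of $L^\perp$. We have $\sigma(\zeta)=e^{\zeta N}\sigma(0)$ for the rational nilpotent operator $Ny=q(y,w)v-q(y,v)w$. Note that $v=Nw^*$, and that
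\begin{equation} \label{e:imaginary}
\Im\sigma(\zeta)=(\Im\zeta)\,v\quad\textrm{if }\Re\zeta=0.
\end{equation}

The manifolds from Step 1, with their two fibrations, belong to countably many algebraic families, and their periods include all very general points of $\mathcal D$. By Baire's theorem, there is a smooth projective family with two relative Lagrangian fibrations, over a smooth connected quasi-projective base $Z$, whose fibres can be marked in $\M$ and whose period map to $\mathcal D$ has maximal rank somewhere. Let $\Gamma'$ be a torsion-free subgroup of finite index in the pointwise stabiliser of $L$ in $\Gamma$. After a finite covering of $Z$, we have a period map $Z\to\Gamma'\backslash\mathcal D$, which is algebraic by Borel's theorem \cite{Borel}. Cutting $Z$ by hyperplanes and shrinking it, we may assume that it is finite and \'etale over a Zariski-open set $Z'\subset\Gamma'\backslash\mathcal D$.

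Choose $m\geq 1$ with $e^{mN}\in\Gamma'$ and put $s=e^{2\pi i\zeta/m}$. Then $\sigma(\zeta)$ defines a map from the punctured $s$-disc to $\Gamma'\backslash\mathcal D$. By \cite{Borel}, it extends across $0$ as a map to the Baily--Borel compactification. As $x$ and $\zeta$ vary, the points $\sigma(\zeta)$ lie in no proper analytic subset of $\mathcal D$. So for a suitable $x$, a small punctured disc maps into $Z'$. After replacing $m$ by a multiple, the map lifts to $Z$, and the lift extends across $0$ as a map to a projective compactification of $Z$. Pull back the family and apply semistable reduction, again replacing $m$ by a multiple. We obtain a projective semistable family $\mathcal Y$ over a disc. Its fibres $Y_s$, $s\neq0$, have two fibrations and have markings in $\M$ with periods $\sigma(\zeta)$, and its monodromy is $e^{mN}$.

Let $\sigma_s$ be the symplectic form on $Y_s$ of class $e^{\zeta N}\sigma(0)$. These classes define a holomorphic section of the canonical extension of the Hodge bundle. By Steenbrink's theorem \cite{Steenbrink}, the forms $\sigma_s$ therefore extend to a relative logarithmic 2-form on $\mathcal Y$. By the Fujiki relation, $\int_{Y_s}\sigma_s^n\wedge\bar\sigma_s^n$ is a positive constant times $\lvert\log\lvert s\rvert\rvert^{2n}$. A chart of $\mathcal Y$ in which $s=z_0\cdots z_l$ contributes $O(\lvert\log\lvert s\rvert\rvert^{l})$ to this integral. If $l=2n$ and $\sigma_s^n$ vanishes at the origin as a logarithmic form, the chart contributes $O(\lvert\log\lvert s\rvert\rvert^{2n-1})$. Consequently there is a chart with $s=z_0\cdots z_{2n}$ in which
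\[ \sigma_s=\sum_{1\leq j<l\leq2n}c_{jl}(z)\,\frac{dz_j}{z_j}\wedge\frac{dz_l}{z_l}, \]
where the $c_{jl}$ are holomorphic and the skew-symmetric matrix given by the $c_{jl}(0)$ is invertible.

\smallskip\noindent
\textit{Step 3: The fibrations in this chart.} Choose positive numbers $r_0,\ldots,r_{2n}$, linearly independent over $\Q$, with sum $1$. For real $s>0$, put
\[ j_s(u)=\big(s^{r_0}(u_1\cdots u_{2n})^{-1},\,s^{r_1}u_1,\ldots,s^{r_{2n}}u_{2n}\big)\in Y_s. \]
This is defined on any given relatively compact subset of $(\C^*)^{2n}$ when $s$ is small. As $s\to0$, $j_s^*\sigma_s$ converges to a translation-invariant symplectic form $\sigma_\infty$ on $(\C^*)^{2n}$.

The tori $\{\lvert z_j\rvert=\lvert s\rvert^{r_j}\}\subset Y_s$ form a trivial bundle over each small circle $\lvert s\rvert=\textrm{const}$. So restriction of cohomology to such a torus is monodromy-invariant, and it kills $v=Nw^*$. By \eqref{e:imaginary}, $\Im j_s^*\sigma_s$ is exact on products of annuli about the unit torus. The class of a relatively ample line bundle also vanishes there, since the bundle is trivial in the chart.

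Every nonzero meromorphic germ $g$ at the origin has a unique leading term $cz^{\nu(g)}$ with respect to the weights $r_j$, and
\begin{equation} \label{e:monomial}
s^{-\langle r,\nu(g)\rangle}\,g\circ j_s\to c\,u^{\bar\nu(g)},\qquad\textrm{where }\bar\nu_j=\nu_j-\nu_0.
\end{equation}
In particular, the image by $j_s$ of a given compact set avoids any given proper subvariety of $\mathcal Y$ for small $s$. Let $\pi$ be one of the two fibrations. The map $\nu$ is a valuation with value group $\Z^{2n+1}$ on the function field of $\mathcal Y$ over the field of meromorphic germs in $s$. This field has transcendence degree $n$ over the function field of the base of $\pi$. By Abhyankar's inequality, the values of $\nu$ on the smaller field form a group of rank at least $n+1$. So there are rational functions $g_1,\ldots,g_n$ on the base such that the $\bar\nu(g_j)$ are linearly independent.

After a monomial change of the coordinates $u$, and after replacing the $g_j$ by products of their powers, we may write $u=(u',u'')\in(\C^*)^n\times(\C^*)^n$ and assume that $u^{\bar\nu(g_j)}=(u''_j)^d$ for some $d\geq1$. By \eqref{e:monomial}, we may replace $u_j''$ by a $d$-th root of a constant multiple of $g_j\circ j_s$. This change of coordinates tends to the identity as $s\to 0$. Let $R'$ and $R''$ be fixed products of annuli about the unit torus in $(\C^*)^n$. For small $s$, the image of $R'\times R''$ lies over the part of $B^\circ$ where the $g_j$ are holomorphic. The $g_j$ are local coordinates at the points of the base in question, since their pullbacks have independent differentials. Hence, in the new coordinates, $\pi\circ j_s$ depends only on $u''$ and defines a local biholomorphism $R''\to B^\circ$.

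Let $\gamma_j$ be the class of the $j$-th coordinate circle in $R'\times\{u''\}$. These classes are monodromy-invariant over $R''$, and an ample class vanishes on $\gamma_j\wedge\gamma_l$. The slices $R'\times\{u''\}$ are Lagrangian for $\sigma_s$, and hence for $\sigma_\infty$. It follows that
\[ \eta_j=\int_{\gamma_j}\sigma_s\ \longrightarrow\ 2\pi i\sum_{l=1}^n a_{jl}\,\frac{du''_l}{u''_l}, \]
where $(a_{jl})$, the mixed block of $\sigma_\infty$, is invertible. Since $\Im\sigma_s$ is exact on $R'\times R''$, we have $\Im\eta_j=dh_j$ on $R''$, and the $a_{jl}$ are real. With suitable additive constants, $h_j\to2\pi\sum a_{jl}\log\lvert u_l''\rvert$. So for small $s$, the $\eta_j$ are a coframe on a connected neighbourhood $R$ of the unit torus which $h$ maps properly onto a ball.

Fix $s>0$ small enough for both fibrations, and take $X_0=Y_s$ and $\sigma_0=\sigma_s/\Im\zeta$. Lemma \ref{l:actions} completes the proof.
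\end{proof}

\section{Monodromy orbits} \label{s:orbits}

\noindent
In this section we prove Theorems \ref{t:main} and \ref{t:rank-one}. The next result is essentially due to Verbitsky \cite{Verbitsky2}. We include a proof, because we need the manifold $X$ itself to recur, and not just a bimeromorphic model of it.

\begin{proposition} \label{p:orbits}
Suppose that $b_2\geq7$, and let $X,X_0\in\M$.

{\rm (i)} If $X$ has rational rank $0$, there is a sequence $t\to0$ in the Kuranishi space of $X_0$ with $X_t\cong X$.

{\rm (ii)} If $X$ has rational rank $1$ and $0\neq v\in\Lambda\cap P_X\cap P_{X_0}$, there is such a sequence with $v\in P_{X_t}$.
\end{proposition}

\begin{proof}
Write $P=P_X$. Let $V=\Lambda_\R$ in case (i) and $V=v^\perp$ in case (ii). Then $V=P'\oplus P^\perp$, where $P'=P\cap V$ contains no nonzero rational vector. Let $Q$ and $H\subset Q$ be the identity components of $SO(V)$ and $SO(P^\perp)$. The group $H$ is simple, and $\Gamma_Q=\Gamma\cap Q$ is an arithmetic lattice in $Q$.

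We claim that no proper rational subalgebra $\mathfrak l$ of $\so(V)$ contains $\so(P^\perp)$. As an $H$-module, such an algebra has the form $\so(P^\perp)\oplus(P''\wedge P^\perp)\oplus\mathfrak a$, with $P''\subsetneq P'$ and $\mathfrak a\subset\so(P')$, and $\mathfrak a=0$ if $P''\neq0$. The common kernel of $[\mathfrak l,\mathfrak l]$ is the orthogonal complement of $P''$ in $P'$. It is nonzero and rational, which is absurd.

The K\"ahler cone $\mathcal K$ of $X$ consists of the classes in the positive cone $\mathcal C\subset P^\perp$ that are positive on all rational curves \cite{Boucksom}. Since the Picard number is not maximal, there is a nonzero $x\in P^\perp$ orthogonal to $\NS(X)$. The open convex cone $\mathcal K+\R x$ meets $\mathcal C$ in $\mathcal K$. It contains lines, so it also meets $\partial\mathcal C\setminus\{0\}$. Thus the image of $\mathcal K$ in the hyperbolic space $\mathcal C/\R_{>0}$ contains a horosphere at each point of a nonempty open subset of the sphere at infinity. Fix a one-parameter unipotent subgroup $U_0\subset H$. It follows that for all $g$ in a nonempty open subset of $H$, the group $U=gU_0g^{-1}$ has an orbit $U\omega\subset\mathcal K$.

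Some such $U$ lies in no proper algebraic $\Q$-subgroup of $SO(V)$. Otherwise, by countability and Baire's theorem, one such subgroup would contain $gU_0g^{-1}$ for an open set of $g$. It would then contain these groups for all $g\in H$, and hence contain $H$, contrary to the claim. By Ratner's theorem, the closure of $\Gamma_QU$ is the product of $\Gamma_Q$ and the identity component of the real points of the smallest $\Q$-subgroup containing $U$ (\cite{Ratner}; \cite{Shah}, Proposition 3.2). So $\Gamma_QU$ is dense in $Q$.

Let $\omega_0$ be a K\"ahler class on $X_0$ with $q(\omega_0)=q(\omega)$. Normalise the symplectic classes $\sigma$ and $\sigma_0$ to have the same norm, with $\Im\sigma=\Im\sigma_0=v$ in case (ii). The positive frames $(\Re\sigma,\Im\sigma,\omega)$ and $(\Re\sigma_0,\Im\sigma_0,\omega_0)$ have the same orientation because $\M$ is connected, so they lie in the same $Q$-orbit. As $U$ fixes $\sigma$, there are $\gamma_k\in\Gamma_Q$ and $\omega_k\in\mathcal K$ with $(\gamma_k\sigma,\gamma_k\omega_k)\to(\sigma_0,\omega_0)$. By the local Torelli theorem, $\gamma_k\sigma$ is the period of $X_{t_k}$ with $t_k\to0$. By openness of the K\"ahler condition, $\gamma_k\omega_k$ is a K\"ahler class on $X_{t_k}$ for large $k$. Now $\gamma_k$ is a parallel transport operator and a Hodge isometry taking a K\"ahler class to a K\"ahler class. By the global Torelli theorem (\cite{Verbitsky1}; \cite{Markman}, Theorem 1.3), $X_{t_k}\cong X$.
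\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:rank-one}]
If $X$ is of $\mathrm{K3}^{[n]}$ or Kummer type and has rational rank $0$, take $X_0$ from Proposition \ref{p:flat}, marked in the same component as $X$. If $X$ has rational rank $1$, take a nonzero $v\in\Lambda\cap P_X$ and $X_0$ from Proposition \ref{p:degeneration}; recall that $b_2=23$ for $\mathrm{K3}^{[n]}$ type and $b_2=7$ for Kummer type. In either case, Proposition \ref{p:orbits} gives a sequence of deformations $X_t\cong X$ of $X_0$ along which both tubes are unobstructed. By Proposition \ref{p:criterion}, $X$ is Oka.
\end{proof}

\section{All fourfolds of $\mathrm{K3}^{[2]}$ type are Oka} \label{s:fourfolds}

\noindent
In this section $U$ denotes the hyperbolic plane, and $E_8$ and $D_{16}^+$ are negative definite. We start with an observation. Let $Y$ be a K3 surface or a hyperk\"ahler manifold such that $\NS(Y)\cong U\oplus E_8^2\oplus K$ and the ample cone is a chamber for the reflections in the classes of square $-2$. Since $U\oplus E_8^2\cong U\oplus D_{16}^+$, there are primitive isotropic classes $e$ with $e^\perp/e$ isomorphic to $E_8^2\oplus K$ and to $D_{16}^+\oplus K$. These definite lattices have different decompositions into indecomposables, so they are not isomorphic. Up to sign, both classes can be made nef by reflections. Hence $Y$ has two independent elliptic or Lagrangian fibrations.

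\begin{proof}[Proof of Theorem \ref{t:fourfolds}]
By Theorem \ref{t:main}, we may assume that $X$ has Picard number $21$. Then $X$ is projective and its transcendental lattice $T$ has rank $2$. The lattice $H^2(X,\Z)$ is the orthogonal complement of a vector $u$ of square $2$ in Markman's even unimodular lattice $\widetilde\Lambda$ of signature $(4,20)$ (see \cite{Markman}, \cite{Addington}). Let $N=T^\perp\subset\widetilde\Lambda$. By Nikulin's uniqueness theorem (\cite{Nikulin}, Corollary 1.13.3), $N\cong U^2\oplus E_8^2\oplus T(-1)$. The ideal $q(u,N)$ is $\Z$ or $2\Z$.

Suppose that it is $\Z$. By Eichler's criterion, $u$ is equivalent under $O(N)$ to a vector of square $2$ in $U$, so some isotropic $e\in N$ has $q(u,e)=1$. By \cite{Addington}, Proposition 5, $X$ is then birational to the Hilbert square of a K3 surface $S$. We have $\NS(S)\cong U\oplus E_8^2\oplus T(-1)$, so $S$ has two independent elliptic fibrations. They give four fibrations of $S\times S$ by elliptic curves, whose tangent lines span the tangent space at a general point. The indeterminacy locus of the generically finite rational map $S\times S\dashrightarrow X$ has codimension at least $2$, so it misses the general fibre of each. Flowing along the fibres, we see that $G(X)$ contains a nonempty Zariski-open set. By Theorem \ref{t:LAP}, $X$ is Oka.

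Suppose that the ideal is $2\Z$, so $N=\Z u\oplus\NS(X)$. The ample cone of $X$ is a chamber for the hyperplanes orthogonal to the algebraic classes of square $-2$, and to those of square $-10$ that pair evenly with $H^2(X,\Z)$ \cite{Mongardi}. If $\delta$ were of the second kind, then $(u+\delta)/2$ would lie in $N$ and pair to $1$ with $u$. So there are no such classes. The lattice $\NS(X)$ has rank $21$ and its discriminant group has at most two generators, so it has $U\oplus E_8^2$ as a direct summand (\cite{Nikulin}, Corollary 1.13.5). Thus $X$ has two independent Lagrangian fibrations. Their fibres through a general point are transverse tori, so $X$ is again Oka by Theorem \ref{t:LAP}.
\end{proof}

\section{Removing or blowing up points} \label{s:blow-up}

\noindent
The behaviour of the Oka property under blowing up is the second problem considered in \cite{FL}. For our manifolds and finite centres we have the following answer.

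\begin{theorem}
Let $X$ be as in Theorem \ref{t:main} or Theorem \ref{t:rank-one}, and let $E\subset X$ be finite. Then $X\setminus E$ and the blow-up of $X$ along $E$ are Oka.
\end{theorem}

\begin{proof}
Take the sequence $X_t\cong X$ from Section \ref{s:orbits} and let $E_t\subset X_t$ correspond to $E$. Passing to a subsequence, we may assume that $E_t$ converges to a finite set $E_0\subset X_0$. Repeat the proof of Proposition \ref{p:criterion} with $G(X_t)$ replaced by $G(X_t\setminus E_t)\cup E_t$. The disc property of $\Omega$ still holds, since by Sard's theorem a disc in $X_t$ with centre outside $E_t$ can be perturbed, keeping its centre, so as to avoid $E_t$. Also, $\iota(M\times\{h\})$ avoids $E_0$ for all $h$ outside a discrete set. We restrict each tube to a small ball about such an $h$ before choosing $A_1$ and $A_2$, so the deformed tubes avoid $E_t$. The rest of the proof is unchanged and shows that $X\setminus E$ is Oka. The blow-up is Oka by Theorem \ref{t:LAP}.
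\end{proof}

\section{Appendix: Propagation of the local approximation property}

\noindent
Here we prove Proposition \ref{p:propagation}. Lemma \ref{l:substitution} is a variant of the scalar substitution lemma in \cite{ADGWX}, Section 3, and the proof of part (ii) follows the argument for surfaces in \cite{OAI}, Section 2.

We use the following standard gluing facts (\cite{ADGWX}, Section 2.2; see also \cite{Forstneric}, Chapter 5). Maps on compact sets are understood to be holomorphic on a neighbourhood. Let $d=\dim Y$, let $P$ be a closed polydisc, and let $A,B\subset\C$ be compact with $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. A map $P\times B\to Y$ is the core $F_B(\cdot,0)$ of a \textit{chart spray}: a holomorphic family $F_B(\cdot,c)$, with $c$ in a polydisc about $0$ in $\C^d$, which is an open embedding in $c$. Let $F_A$ be a holomorphic family over $P\times A$ with the same parameters. If $F_A$ is close enough to $F_B$ over a fixed neighbourhood of $P\times(A\cap B)$, there are holomorphic maps $a$ and $b$, as small as desired, such that $F_A(\cdot,a(\cdot))$ and $F_B(\cdot,b(\cdot))$ together define a map on $P\times(A\cup B)$.

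Call a map $P\times K\to Y$, where $K\subset\C$ is a closed Jordan disc, \textit{extendable} if for every large $r$ it is a uniform limit of maps $P\times\overline\D_r\to Y$. Call a holomorphic map $g:O\to Y$, where $O\subset\C^k$ is open, \textit{good} if $g\circ u$ is extendable for all $P$, $K$, and $u:P\times K\to O$. Constant maps are good.

\begin{lemma} \label{l:substitution}
Let $V\subset Y$ be open and $g:O\to V$ be good as a map to $Y$. Let $s:V\times\D_\delta\to Y$ be a locally uniform limit of holomorphic maps $s_\nu:V\times\D_{r_\nu}\to Y$ with $s_\nu(y,0)=y$ and $r_\nu\to\infty$. Then $(x,\zeta)\mapsto s(g(x),\zeta)$ is good on $O\times\D_\delta$.
\end{lemma}

\begin{proof}
Let $(u,\varphi):P\times K\to O\times\D_\delta$ and $r$ be given, with $K\subset\D_r$. We work over a slightly larger polydisc, still called $P$. Attach to $K$ an arc that ends outside $\overline\D_r$, and extend $u$ to be constant along it. Apply Mergelyan's theorem to the coefficients of a Taylor polynomial of $u$ in the variables of $P$. We may then assume that $u$ maps $P\times K'$ into $O$, where $K'$ is a closed Jordan disc containing $K$ and the arc in its interior. Choose Jordan domains $N\Subset N'\Subset\operatorname{int}K'$ containing $K$ and the arc, and put $A=\overline{N'}\cap\overline\D_r$ and $B=\overline\D_r\setminus N$. The disjoint union $K\cup B$ has connected complement.

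Approximate $g\circ u$ on $P\times K'$ by a map defined on the product of $P$ with a disc containing $K'\cup\overline\D_r$. Let $F$ be a chart spray with this core, whose values over $P\times K'$ lie in a compact subset of $V$. By the Oka--Weil theorem, there is a polynomial $\psi$ that is as close as we like to $\varphi$ on $P\times K$ and to $0$ on a fixed neighbourhood of $P\times B$. For large $\nu$, the family $F_A=s_\nu(F,\psi)$ is defined over $P\times K'$. It is close to $F$ near $P\times(A\cap B)$ and to $s(F,\varphi)$ over $P\times K$. Gluing it to $F_B=F$ gives the required approximation of $s(g\circ u,\varphi)$.
\end{proof}

If $x\in G(Y)$, then $d$ applications of the lemma, starting from the constant map $x$, give a good chart about $x$. Conversely, suppose that $F:P\times\overline\D_\delta\to Y$ is extendable and that $F(\cdot,0)$ is a chart about $x$. If $F_\nu$ are approximating maps on larger and larger discs, then
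\begin{equation} \label{e:centred}
(y,z)\mapsto F_\nu\big(F_\nu(\cdot,0)^{-1}(y),z\big)
\end{equation}
is a sequence of the kind occurring in the definition of $G(Y)$. Taking $F(p,z)=g(p+ze_j)$, where $g$ is a good chart and $e_j$ are the coordinate vectors, we see that $x\in G(Y)$ if and only if there is a good chart about $x$.

\begin{proof}[Proof of Proposition \ref{p:propagation}]
(i) Let $e(w)\in G(Y)$, let $e^{-1}$ be the local inverse taking $e(w)$ to $w$, and let $g$ be a small good chart about $e(w)$. For $c\in\C^n$, apply Lemma \ref{l:substitution} to $s(y,\zeta)=e((\zeta c)\cdot e^{-1}(y))$, which is entire in $\zeta$. Then $s(g(\cdot),1)$ is a good chart about $e(c\cdot w)$.

(ii) Let $F:P\times\overline\D\to Y$ satisfy $F(\{0\}\times\partial\D)\subset G(Y)$. We claim that $F$ is extendable after shrinking $P$ about $0$. Divide $\partial\D$ into arcs $I_1,\ldots,I_k$, $k\geq2$, and shrink $P$ so that $F(P\times I_j)$ lies in the image $V_j$ of a good chart. Given $r>1$, let $K_0$ be the union of $\overline\D$ and the radial segments from the endpoints of the arcs to $\partial\D_r$. Precompose $F$ with a polynomial in $z$ that approximates the radial retraction $K_0\to\overline\D$. We get a map on $P\times K_0$, close to $F$ on $P\times\overline\D$, that takes $P\times C_j$ into $V_j$, where $C_j$ is the union of $I_j$ and the two adjacent segments.

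Let $S_j=\{1\leq\lvert z\rvert\leq r,\ z/\lvert z\rvert\in I_j\}$ and $K_j=K_{j-1}\cup S_j$, so $K_{j-1}\cap S_j=C_j$. Suppose that we have a map on $P\times K_{j-1}$ with the properties just stated. A small chart spray with this core has values in $V_j$ over a thin closed Jordan disc $K$ containing $C_j$ in its interior. Regarding the spray parameter as part of $P$, we approximate the spray over $K$ by a family over a large disc. Take a compact neighbourhood $C\subset\operatorname{int}K$ of $C_j$, and glue over $A=S_j\cup(C\cap K_{j-1})$ and $B=K_{j-1}\cup(C\cap S_j)$. This gives a map on $P\times K_j$ that is arbitrarily close to the previous one on $P\times K_{j-1}$. Since $K_k=\overline\D_r$, the claim follows.

Now let $\Phi(z,c)$ be a chart spray with core $f$. Apply the claim and \eqref{e:centred} to $F(p,z)=\Phi(z,p+zc)$ for small $c\in\C^d$. As $c$ varies, the derivatives $\partial_zF(0,0)$ span $T_{f(0)}Y$, so $f(0)\in G(Y)$. The other points of the disc are reached by reparametrising $f$.
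\end{proof}

\end{document}
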